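\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsfonts,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}

\title{Simple zeros of $L$-series of half-integral weight}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $f$ be a holomorphic cusp form of half-integral weight $k\ge \frac52$ and arbitrary level whose $L$-series has a self-dual functional equation. We prove, unconditionally, that a positive proportion of the zeros of $L(s,f)$ are simple and lie on the critical line. We also show that a self-dual Dirichlet series of degree two whose coefficients have a finite, positive mean square has $\gg T^{1-\varepsilon}$ simple zeros on the critical line up to height $T$. Neither result requires an Euler product.
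\end{abstract}
\maketitle

\section{Introduction}

Let $k\ge\frac32$ be half an odd integer, let $4\mid N$, and write $S_k(N,\chi)$ for the space of holomorphic cusp forms of weight $k$ and character $\chi$ on $\Gamma_0(N)$. Put $S_k^*(N,\chi)=S_k(N,\chi)$ if $k\ge\frac52$. If $k=\frac32$, let $S_k^*(N,\chi)$ be the orthogonal complement of the unary theta series. A form in $S_k^*(N)=\bigoplus_\chi S_k^*(N,\chi)$ has a Fourier expansion and an $L$-series
\[
f(z)=\sum_{n=1}^\infty a_f(n)\,n^{(k-1)/2}e^{2\pi inz},\qquad L(s,f)=\sum_{n=1}^\infty\frac{a_f(n)}{n^s},
\]
and $L(s,f)$ continues to an entire function. We call $f$ \emph{self-dual} if, for some $Q>0$ and some $\omega$ with $|\omega|=1$, the function $\Lambda(s)=Q^s\Gamma(s+\frac{k-1}2)L(s,f)$ satisfies
\begin{equation}\label{eq:fe}
\Lambda(s)=\omega\,\overline{\Lambda(1-\bar s)}.
\end{equation}
This is the symmetry that distinguishes the line $\Re(s)=\frac12$. It holds for every eigenfunction of the Fricke involution with real coefficients. More generally, it holds for the fixed points of the antilinear involution
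\[
f(z)\longmapsto(-i\sqrt N z)^{-k}\,\overline{f\big(1/(N\bar z)\big)},
\]
so the self-dual forms span $S_k^*(N)$.

\smallskip

If $f\ne0$, then $L(s,f)$ has $\sim\frac T\pi\log T$ non-trivial zeros with ordinates in $(0,T]$. These series do not have Euler products in general, and the computations of Yoshida \cite{Yo} show that they can vanish off the critical line. For a Dirichlet series $F$, let $N_0^s(T,F)$ count the simple zeros $\frac12+i\gamma$ of $F$ with $0<\gamma\le T$. We know of no earlier proof that $L(s,f)$ has infinitely many simple zeros. Our main result gives the correct order of magnitude for their number.

\begin{theorem}\label{thm:main}
Let $f\in S_k^*(N)$ be non-zero and self-dual, and put $F(s)=L(s,f)$. Then
\[
N_0^s(T,F)\gg_f T\log T
\]
for all large $T$. Thus a positive proportion of the zeros of $L(s,f)$ are simple and on the critical line.
\end{theorem}

The form $f$ need not be a Hecke eigenform. Much of the argument applies to any series of degree two. We say that $F(s)=\sum_{n\ge1}a(n)n^{-s}$ is \emph{admissible} if
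\begin{enumerate}
\item[(A1)] $\sum_{n\le x}|a(n)|^2\sim c_Fx$ as $x\to\infty$, for some $c_F>0$;
\item[(A2)] $F$ continues to an entire function of finite order;
\item[(A3)] $\Lambda(s)=Q^s\,\Gamma(\frac{s+\mu_1}2)\Gamma(\frac{s+\mu_2}2)F(s)$ satisfies \eqref{eq:fe} for some $Q>0$, $\mu_1,\mu_2\in\mathbb C$ and $|\omega|=1$.
\end{enumerate}
The series in Theorem \ref{thm:main} are admissible, by the duplication formula and the Rankin--Selberg estimate \eqref{eq:RS}. For the same reasons, so are the $L$-series of self-dual cusp forms of integral weight. Here the group may be non-congruence or non-arithmetic; cusp forms with real coefficients on the Hecke triangle groups are examples.

\begin{theorem}\label{thm:general}
Let $F$ be admissible and let $\varepsilon>0$. Then, for all large $T$,
\[
N_0^s(T,F)\gg_F T(\log T)^3\Bigg(\sum_{n\le T}\frac{|a(n)|^2d(n)}{n}\Bigg)^{-2}\gg_{F,\varepsilon}T^{1-\varepsilon},
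\]
where $d(n)$ is the divisor function.
\end{theorem}

Some condition like (A1) is needed. The square of the $L$-function of a non-trivial primitive Dirichlet character satisfies (A2) and (A3) and has no simple zeros. In that case the sum in (A1) has order $x(\log x)^3$.

\subsection{Earlier work on critical zeros and simple zeros}

One group of methods detects sign changes on the critical line. Hafner \cite{Haf} used Selberg's mollifier to find $\gg T\log T$ of them for Hecke eigenforms of integral weight and level one. In half-integral weight, Meher, Pujahari and Srinivas \cite{MPS1} and Meher, Pujahari and Shankhadhar \cite{MPS2} proved that certain self-dual forms have infinitely many critical zeros, and Ribeiro \cite{Ri} gave the first quantitative bounds. A sign change shows only that a zero has odd order, so arguments of this kind do not produce simple zeros.

\smallskip

In degree one, Levinson's method gives a positive proportion of simple critical zeros \cite{Le,HB}. So does the recent pair correlation argument of Alp\"oge and Furman \cite{AF}; see also Lamzouri \cite{La} for linear combinations of Dirichlet $L$-functions. Both methods start from an Euler product, which supplies the mollifier in the first case and the explicit formula in the second.

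\smallskip

In degree two, Conrey and Ghosh \cite{CG} proved that Ramanujan's $L$-function has infinitely many simple zeros, and Booker \cite{Bo} did the same for every holomorphic newform of integral weight. For these newforms, de Faveri \cite{dF} showed that the number of simple zeros up to height $T$ is $\Omega(T^{2/27-\varepsilon})$, and Pearce-Crump \cite{PC} has improved the exponent. These results do not place the zeros on the critical line. Under the generalized Riemann hypothesis, Milinovich and Ng \cite{MN} obtained $\gg T(\log T)^{-\varepsilon}$ simple zeros. For such a newform the sum in Theorem \ref{thm:general} is $O((\log T)^2)$, so that theorem gives $\gg T/\log T$ simple critical zeros with no hypothesis.

\subsection{Auxiliary propositions}

Let $T$ be large, and write
\[
\cL=\log T,\qquad \ell(n)=\frac{\log(T/n)}{\cL},\qquad \|g\|_p=\bigg(\frac1T\int_T^{2T}|g(t)|^p\,dt\bigg)^{1/p}.
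\]
To an admissible series $F$ we attach the short Dirichlet polynomial
\[
A(t)=\sum_{n\le\sqrt T}\frac{a(n)\ell(n)}{n^{1/2+it}}.
\]
Let $\mathcal Z$ consist of $T$, $2T$, and all $\gamma\in(T,2T]$ for which $\frac12+i\gamma$ is a simple zero of $F$. Define
\[
\cE=\big\{t\in[T,2T]:\operatorname{dist}(t,\mathcal Z)<100/\cL\big\}.
\]
The measure of this set satisfies
\begin{equation}\label{eq:measure}
|\cE|\le\frac{200}{\cL}\big(N_0^s(2T,F)-N_0^s(T,F)+2\big).
\end{equation}
Our first proposition says that a fixed share of the mean square of $A$ lies close to the simple zeros.

\begin{proposition}\label{prop:mass}
If $F$ is admissible and $T$ is large, then
\[
\int_{\cE}|A(t)|^2\,dt\ge\frac{c_F}{200}\,T\cL.
\]
\end{proposition}

The second says that, in half-integral weight, this mean square cannot concentrate on a small set.

\begin{proposition}\label{prop:UI}
Let $F(s)=L(s,f)$ with $f\in S_k^*(N)$, and let $\varepsilon>0$. There is a constant $C=C(f,\varepsilon)$ such that, for all large $T$, we can write $A=A_1+A_2$ with
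\[
\|A_1\|_4\le C\sqrt{\cL}\qquad\text{and}\qquad\|A_2\|_2\le\varepsilon\sqrt{\cL}.
\]
Here $f$ need not be self-dual.
\end{proposition}

\subsection{The proofs of Theorems \ref{thm:main} and \ref{thm:general}}

Both theorems follow from these propositions by H\"older's inequality.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Proposition \ref{prop:UI} with $\varepsilon=\frac12\sqrt{c_F/200}$. Then Proposition \ref{prop:mass} gives
\[
2\varepsilon\sqrt{\cL}\le\|\mathbf 1_{\cE}A\|_2\le\Big(\frac{|\cE|}{T}\Big)^{1/4}\|A_1\|_4+\|A_2\|_2\le\bigg(C\Big(\frac{|\cE|}{T}\Big)^{1/4}+\varepsilon\bigg)\sqrt{\cL}.
\]
Hence $|\cE|\ge(\varepsilon/C)^4T$, and \eqref{eq:measure} shows that $N_0^s(2T,F)-N_0^s(T,F)\gg T\cL$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Put $S=\sum_{n\le T}|a(n)|^2d(n)/n$. By (A1), $S\ll_\varepsilon T^{\varepsilon/2}$. The Dirichlet polynomial $A^2$ has length at most $T$. Lemma \ref{lem:MV}, Cauchy's inequality, and the bound $d(n_1n_2)\le d(n_1)d(n_2)$ therefore give
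\[
\|A\|_4^4\ll\sum_{n\le T}\frac1n\bigg(\sum_{n_1n_2=n}|a(n_1)a(n_2)|\bigg)^2\le S^2.
\]
By Proposition \ref{prop:mass}, $\cL\ll(|\cE|/T)^{1/2}\|A\|_4^2$. Thus $|\cE|\gg T\cL^2S^{-2}$, and the theorem follows from \eqref{eq:measure}.
\end{proof}

\smallskip

\noindent{\sc Remarks.}

\smallskip

\noindent{\it 1.} Proposition \ref{prop:mass} rests on the following observation. A real-analytic function $g$ with no simple real zeros satisfies, apart from boundary terms,
\[
\frac23\int (g')^2\le\int\Big(g''+\frac g2\Big)^2 .
\]
After rescaling, the Hardy function of $F$ has its frequencies spread uniformly over $[-1,1]$. For such a function the two sides are in the ratio of $\frac23\int_0^1x^2\,dx=\frac29$ to $\int_0^1(\frac12-x^2)^2\,dx=\frac7{60}$, so the inequality fails. It still fails if, on the left, we keep only the frequencies with $|x|\ge\frac12$. These are the frequencies that come from $A(t)$. Hall \cite{Hal} compared moments of Hardy's function with an integral inequality in a similar way, using Wirtinger's inequality to find large gaps between zeros of $\zeta(s)$.

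\smallskip

\noindent{\it 2.} The proportion in Theorem \ref{thm:main} depends on $f$, and we have not made it explicit. For a general admissible series we do not obtain a positive proportion. Our proof of Proposition \ref{prop:UI} uses the theta multiplier.

\subsection{Conventions and notation}
We write $s=\sigma+it$, and $p$ always denotes a prime. Implied constants may depend on $F$ or $f$, and $o(1)$ refers to the limit $T\to\infty$. The inner product belonging to $\|\cdot\|_2$ is $\langle\cdot,\cdot\rangle$, and $\mathbf 1_X$ is the indicator function of $X$.

\subsection{Organization of the article}
Section 2 contains the facts that we need about forms of half-integral weight. In \S3 we compute mean squares of the Hardy function and its derivatives, and in \S4 we prove the integral inequality. Section 5 treats averages of the coefficients $a_f(n)$. Proposition \ref{prop:mass} is deduced in \S6 from \S\S3--4, and Proposition \ref{prop:UI} is deduced in \S7 from \S5.

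\section{Properties of modular forms of half-integral weight}

Our reference is Shimura \cite{Sh}. A form $f\in S_k(N,\chi)$ satisfies
\begin{equation}\label{eq:transf}
f\Big(\frac{az+b}{cz+d}\Big)=\chi(d)\Big(\frac cd\Big)\epsilon_d^{-2k}(cz+d)^kf(z)\quad\text{for }\begin{pmatrix}a&b\\c&d\end{pmatrix}\in\Gamma_0(N),
\end{equation}
where $\epsilon_d$ is $1$ or $i$ according as $d\equiv1$ or $3\pmod4$. The function $y^{k/2}|f(z)|$, where $y=\Im(z)$, is bounded. We normalize the Petersson product by
\[
(f,g)=\frac1{\operatorname{vol}(\Gamma\backslash\mathfrak h)}\int_{\Gamma\backslash\mathfrak h}f(z)\overline{g(z)}\,y^k\,d\mu,\qquad d\mu=\frac{dx\,dy}{y^2},
\]
where $\mathfrak h$ is the upper half-plane and $\Gamma$ is any sufficiently small congruence subgroup. With this normalization, an average over $\Gamma\backslash\mathfrak h$ is unchanged by a substitution $z\mapsto\alpha z$ with $\alpha\in GL_2^+(\mathbb Q)$. For every $f\in\bigoplus_\chi S_k(N,\chi)$, the Rankin--Selberg method and the Wiener--Ikehara theorem give the classical estimate
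\begin{equation}\label{eq:RS}
\sum_{n\le x}|a_f(n)|^2=\frac{(4\pi)^k}{\Gamma(k)}(f,f)\,x+o(x)\qquad(x\to\infty).
\end{equation}
In particular, $a_f(n)=o(\sqrt n)$.

\smallskip

For $f\in S_k(N,\chi)$ and a positive integer $u$, put
\[
f_u(z)=\sum_{n=1}^\infty a_f(un)\,n^{(k-1)/2}e^{2\pi inz}=u^{-(k+1)/2}\sum_{j=0}^{u-1}f\Big(\frac{z+j}u\Big).
\]
The second expression shows that
\begin{equation}\label{eq:sup}
y^{k/2}|f_u(z)|\ll\sqrt u.
\end{equation}
By \cite[Proposition 1.5]{Sh}, we have $f_u\in S_k(Nu,\chi\chi_u)$, where $\chi_u$ is the character of $\mathbb Q(\sqrt u)$. Moreover, $f_{p^2}\in S_k(N,\chi)$ if $p\mid N$.

\smallskip

For $p\nmid N$, the normalized Hecke operator $p^{1-k}T(p^2)$ sends $f$ to the form with coefficients
\begin{equation}\label{eq:Hecke}
a_f(p^2n)+\chi(p)\Big(\frac{(-1)^{k-1/2}n}{p}\Big)\frac{a_f(n)}{\sqrt p}+\chi(p)^2a_f(n/p^2).
\end{equation}
The space $S_k^*(N,\chi)$ has a basis of common eigenfunctions of these operators. Their Shimura lifts are cusp forms \cite{Sh,Ci}, so by Deligne's theorem \cite{De} the eigenvalues have modulus at most $2$.

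\smallskip

The following lemma is where the theta multiplier enters.

\begin{lemma}\label{lem:orth}
Let $f\in S_k(N,\chi)$.
\begin{enumerate}
\item[\textup{(i)}] If $uv$ is not a square, then $(f_u,f_v)=0$.
\item[\textup{(ii)}] If $u$ is squarefree and coprime to $N$, then $(f_u,f_u)=(f,f)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i), the forms $f_u$ and $f_v$ have different characters on $\Gamma_0(Nuv)$, so they are orthogonal.

For (ii), note that $f_{up}=(f_u)_p$. By induction, it is enough to treat $u=p$ with $p\nmid N$. Let $I_j$ be the Petersson product of $f(z+j/p)$ with $f(z)$. Taking norms in the identity
\[
p^{(k-1)/2}f_p(pz)=\frac1p\sum_{j=0}^{p-1}f\Big(z+\frac jp\Big)
\]
gives $(f_p,f_p)=\sum_{j=0}^{p-1}I_j$. Since $I_0=(f,f)$, it suffices to prove that
\begin{equation}\label{eq:Ij}
I_j=\Big(\frac jp\Big)I_1\qquad(1\le j\le p-1).
\end{equation}
Choose a positive multiple $b$ of $N$ with $bj\equiv j-1\pmod p$, and put $d=1+bj$. The matrices
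\[
\gamma=\begin{pmatrix}1&0\\pb&1\end{pmatrix},\qquad\gamma'=\begin{pmatrix}1-b&(j-d)/p\\pb&d\end{pmatrix}
\]
lie in $\Gamma_0(N)$, and $\gamma(z+j/p)=\gamma'z+1/p$. Since $d\equiv1\pmod b$ and $4\mid N\mid b$, we have $\chi(d)=\epsilon_d=(\frac bd)=1$. By quadratic reciprocity, $(\frac pd)=(\frac dp)=(\frac jp)$. Hence \eqref{eq:transf} gives
\[
f\Big(\gamma'z+\frac1p\Big)=(pbz+d)^kf\Big(z+\frac jp\Big),\qquad f(\gamma'z)=\Big(\frac jp\Big)(pbz+d)^kf(z).
\]
Substituting $z\mapsto\gamma'z$ in the integral defining $I_1$ now yields \eqref{eq:Ij}.
\end{proof}

\section{Some estimates for the Hardy function and its derivatives}

In this section $F$ is admissible. We begin with the mean-value theorem of Montgomery and Vaughan \cite[Corollary 3]{MV}.

\begin{lemma}\label{lem:MV}
If $\sum_nn|c(n)|^2<\infty$, then
\[
\Big\|\sum_nc(n)n^{-it}\Big\|_2^2=\sum_n|c(n)|^2\Big(1+O\Big(\frac nT\Big)\Big).
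\]
\end{lemma}

For an analytic function $G$, write $\overline G(s)=\overline{G(\bar s)}$. Condition (A3) says that $F(s)=\Delta(s)\overline F(1-s)$, where
\[
\Delta(s)=\omega\,Q^{1-2s}\prod_{j=1}^2\frac{\Gamma\big(\frac12(1-s+\overline{\mu_j})\big)}{\Gamma\big(\frac12(s+\mu_j)\big)}.
\]
For bounded $\sigma$ and large $t$, Stirling's formula shows that $\Delta(s)$ is holomorphic and that
\begin{equation}\label{eq:Delta}
|\Delta(s)|\asymp t^{1-2\sigma}.
\end{equation}
By the Phragm\'en--Lindel\"of principle, $F$ has polynomial growth in vertical strips. Since $|\Delta(\frac12+it)|=1$ for real $t$, we may write $\Delta(\frac12+it)=e^{-2i\vartheta(t)}$. Here $\vartheta$ is holomorphic in a half-strip $\Re(t)\ge t_0$, $|\Im(t)|\le1$, is real on the real axis, and satisfies
\begin{equation}\label{eq:theta}
\vartheta'(t)=\log t+O(1),\qquad\vartheta''(t)=t^{-1}+O(|t|^{-2}).
\end{equation}
The Hardy function
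\[
Z(t)=e^{i\vartheta(t)}F(\tfrac12+it)
\]
is real for real $t\ge t_0$. Its simple real zeros are the ordinates of the simple critical zeros of $F$. We put $Z_j=\cL^{-j}Z^{(j)}$.

\smallskip

For a sequence $b$ with $|b(n)|\le1$, define
\[
D[b](t)=\sum_{n\le T}\frac{a(n)b(n)}{n^{1/2+it}},\qquad Z[b](t)=2\Re\big(e^{i\vartheta(t)}D[b](t)\big).
\]
Lemma \ref{lem:MV} and (A1) show that $\|D[b]\|_2\ll\sqrt{\cL}$. The next lemma is an approximate functional equation in mean square, of the kind introduced by Ramachandra \cite{Ra}; compare \cite[Lemma 3.4]{MN} for the first derivative of a newform $L$-function.

\begin{lemma}\label{lem:afe}
For $j=0,1,2$, we have $\big\|Z_j-Z[(i\ell)^j]\big\|_2\ll1$.
\end{lemma}

\begin{proof}
Let $G(s)=\sum_{n\le T}a(n)n^{-s}$ and $H=F-G$. By the functional equation,
\begin{equation}\label{eq:R}
R(s):=H(s)-\Delta(s)\overline G(1-s)=\Delta(s)\overline H(1-s)-G(s).
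\end{equation}
Lemma \ref{lem:MV} and (A1) give, uniformly for real $v$,
\begin{align*}
\|H(\sigma+it+iv)\|_2&\ll T^{-3/4}&&\text{if }\sigma=\tfrac54+O(1/\cL),\\
\|G(\sigma+it+iv)\|_2&\ll T^{3/4}&&\text{if }\sigma=-\tfrac14+O(1/\cL),
\end{align*}
where the norms are taken in $t$. We combine these bounds with \eqref{eq:Delta}, using the first expression in \eqref{eq:R} in the first range of $\sigma$ and the second expression in the second range. In both ranges, for $|v|\le2\cL$, we obtain
\begin{equation}\label{eq:Rbound}
\|R(\sigma+it+iv)\|_2\ll T^{1/2-\sigma}.
\end{equation}

Now let $s=\frac12+i(t+\alpha)$, where $T\le t\le2T$ and $\alpha$ is complex with $|\alpha|\le1/\cL$. By Cauchy's formula,
\[
R(s)=\frac1{2\pi i}\oint R(s+w)\,T^we^{w^2}\,\frac{dw}w,
\]
the contour being the rectangle with vertices $\pm\frac34\pm i\cL$. The horizontal sides contribute $O(T^{O(1)}e^{-\cL^2})$. On the vertical sides we use Minkowski's inequality and \eqref{eq:Rbound}. This shows that $\|R(\frac12+i(t+\alpha))\|_2\ll1$.

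The function $R^*(t)=e^{i\vartheta(t)}R(\frac12+it)$ is holomorphic near $[T,2T]$ and equals $Z(t)-Z[1](t)$ for real $t$. By \eqref{eq:theta} we have $e^{i\vartheta(t+\alpha)}\ll1$, so $\|R^*(t+\alpha)\|_2\ll1$. Cauchy's formula on the circle $|\alpha|=1/\cL$ now gives
\[
\big\|Z^{(j)}-Z[1]^{(j)}\big\|_2\ll\cL^j.
\]
Finally, $\vartheta'(t)-\log n=\cL\ell(n)+\delta(t)$, where $\delta(t)$ is bounded and does not depend on $n$. Differentiating $Z[1]$ term by term, we find for $j\le2$ that
\[
\big\|\cL^{-j}Z[1]^{(j)}-Z[(i\ell)^j]\big\|_2\ll\cL^{-1}\big(\|D[1]\|_2+\|D[\ell]\|_2\big)\ll1.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:inner}
If $|b_1(n)|\le1$ and $|b_2(n)|\le1$, then
\[
\big\langle Z[b_1],Z[b_2]\big\rangle=2\Re\sum_{n\le T}\frac{|a(n)|^2b_1(n)\overline{b_2(n)}}{n}+O\big(\sqrt{\cL\log\cL}\,\big).
\]
\end{lemma}

\begin{proof}
We have
\[
Z[b_1]Z[b_2]=2\Re\big(D[b_1]\overline{D[b_2]}\big)+2\Re\big(e^{2i\vartheta}D[b_1]D[b_2]\big).
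\]
By Lemma \ref{lem:MV} and polarization, the mean of the first term is the stated sum plus $O(1)$.

In the second term, the part of $D[b_1]$ or $D[b_2]$ with $T/\cL<n\le T$ has norm $O(\sqrt{\log\cL})$. Removing these parts changes the mean by $O(\sqrt{\cL\log\cL})$. If $m,n\le T/\cL$, then by \eqref{eq:theta} the function $2\vartheta'(t)-\log mn$ is increasing and at least $1$ on $[T,2T]$. The first derivative test \cite[Lemma 4.2]{Ti} gives $\int_T^{2T}e^{2i\vartheta(t)}(mn)^{-it}\,dt\ll1$. The remaining terms therefore contribute
\[
\ll\frac1T\bigg(\sum_{n\le T/\cL}\frac{|a(n)|}{\sqrt n}\bigg)^2\ll\frac1{\cL}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:moments}
Let $P(t)=2\Re\big(ie^{i\vartheta(t)}A(t)\big)$ and $V=2c_F\cL$. Then
\[
\|Z_1\|_2^2\sim\frac V3,\qquad\big\|Z_2+\tfrac12Z_0\big\|_2^2\sim\frac{7V}{60},\qquad\langle Z_1,P\rangle\sim\|P\|_2^2\sim\frac{7V}{24}.
\]
\end{lemma}

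\begin{proof}
If $\phi$ is piecewise polynomial on $[0,1]$, then (A1) and partial summation give
\[
2\sum_{n\le T}\frac{|a(n)|^2}{n}\,\phi(\ell(n))=V\int_0^1\phi(x)\,dx+o(\cL).
\]
By Lemma \ref{lem:afe}, we may replace $Z_1$ by $Z[i\ell]$ and $Z_2+\frac12Z_0$ by $Z[\frac12-\ell^2]$. Also $P=Z[i\ell\,\mathbf 1_{\ell\ge1/2}]$. The result follows from Lemma \ref{lem:inner}, because
\[
\int_0^1x^2\,dx=\frac13,\qquad\int_0^1\Big(\frac12-x^2\Big)^2dx=\frac7{60},\qquad\int_{1/2}^1x^2\,dx=\frac7{24}.\qedhere
\]
\end{proof}

\section{An integral inequality}

The quotient $(g')^2/g$ has poles only at the simple zeros of $g$, a fact that also underlies the method of Conrey and Ghosh \cite{CG}. We combine it with an integration by parts that is familiar for non-negative functions in the theory of degenerate parabolic equations (see Bernis \cite{Be}).

\begin{lemma}\label{lem:ineq}
Let $g\not\equiv0$ be real-valued and real-analytic on a neighborhood of a compact interval $I$. Let $\psi$ be a real Lipschitz function on $I$ that vanishes at the endpoints of $I$ and at every simple zero of $g$ in $I$. Then, for every $\kappa>0$,
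\[
\frac{4\kappa}3\int_I\psi^2(g')^2\le\int_I\Big(\psi\,(g''+\kappa g)+\frac23\,\psi'g'\Big)^2 .
\]
\end{lemma}

\begin{proof}
Put $h=g''+\kappa g$ and $q=(g')^2/g$. At a zero of $g$ of order $m$, the function $q$ has order $m-2$. It is therefore analytic on $I$ except for simple poles at the finitely many simple zeros of $g$. Away from these points, $gq=(g')^2$ and $(g'q)'=3g''q-q^2$. Hence, almost everywhere,
\begin{align*}
\Big(\psi h+\frac23\psi'g'\Big)^2-\Big(\psi h+\frac23\psi'g'-\frac23\psi q\Big)^2
&=\frac43\psi^2hq-\frac49\psi^2q^2+\frac89\psi\psi'g'q\\
&=\frac{4\kappa}3\psi^2(g')^2+\frac49\big(\psi^2g'q\big)'.
\end{align*}
Since $\psi$ is Lipschitz and vanishes at the poles of $q$, the function $\psi q$ is bounded. Thus every term above is bounded, and $\psi^2g'q$ tends to zero at the simple zeros of $g$ and at the endpoints of $I$. The derivative of $\psi^2g'q$ therefore has integral zero over $I$. Integrating the identity and discarding the second square proves the lemma.
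\end{proof}

\noindent{\sc Remark.} The constant $\frac43$ is best possible. The function $g(x)=\cos^3x$ has no simple zeros, and $\int(g''+3g)^2=4\int(g')^2$ over a period.

\section{Averages of the Fourier coefficients $a_f(n)$}

We first need a Rankin--Selberg estimate with polynomial dependence on two dilation parameters. Put $W(x)=\exp(-\log^2x)$.

\begin{lemma}\label{lem:RS}
Let $f\in S_k(N,\chi)$. For all positive integers $u,v$ and all $x>0$,
\[
\sum_{n=1}^\infty a_f(un)\overline{a_f(vn)}\,W\Big(\frac nx\Big)=C_k\,(f_u,f_v)\,x+O\big((uv)^5x^{3/4}\big),
\]
where $C_k=\sqrt\pi\,e^{1/4}(4\pi)^k/\Gamma(k)$.
\end{lemma}

\begin{proof}
Put $q=Nuv$, and let $\xi$ be the real even character $\chi_u\chi_v$, taken modulo $q$. Define
\[
\Phi(z)=y^kf_u(z)\overline{f_v(z)},\qquad E(z,s)=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma_0(q)}\xi(d)\,\Im(\gamma z)^s,
\]
where $d$ is the lower right entry of $\gamma$. Then $\Phi(\gamma z)=\xi(d)\Phi(z)$. For $\sigma>1$, unfolding gives
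\begin{equation}\label{eq:unfold}
\mathcal D(s):=\sum_{n=1}^\infty\frac{a_f(un)\overline{a_f(vn)}}{n^s}=\frac{(4\pi)^{s+k-1}}{\Gamma(s+k-1)}\int_{\Gamma_0(q)\backslash\mathfrak h}\Phi(z)E(z,s)\,d\mu .
\end{equation}

A crude bound for $E(z,s)$ will suffice. Let $z^*$ be a point of the standard fundamental domain that is $SL_2(\mathbb Z)$-equivalent to $qz$, and put $Y=\Im(z^*)$. Then
\[
2q^sL(2s,\xi)E(z,s)=\sum_{(c,d)\ne(0,0)}\frac{\xi(d)(qy)^s}{|cqz+d|^{2s}}=\sum_{(c,d)\ne(0,0)}\frac{w(c,d)\,Y^s}{|cz^*+d|^{2s}},
\]
where $w$ is periodic modulo $q$ and $|w|\le1$. Each non-zero pair satisfies $|cz^*+d|^2/Y\ge1/Y$. For $X\ge1/Y$, the number of non-zero pairs in a given class modulo $q$ with $|cz^*+d|^2/Y\le X$ is $\pi X/q^2+O(\sqrt{XY})$. By partial summation, $E(z,s)$ continues to $\sigma>\frac12$ with at most a simple pole at $s=1$, and
\[
E(z,s)\ll q^2|s|\,Y^\sigma\qquad\big(\tfrac34\le\sigma\le2,\ \ |s-1|\ge\tfrac14\big).
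\]
If $\xi$ is non-principal, then $w$ has mean zero and there is no pole. If $\xi$ is principal, the residue has its usual value $1/\operatorname{vol}(\Gamma_0(q)\backslash\mathfrak h)$.

Since $\Phi$ decays exponentially at the cusps, \eqref{eq:unfold} continues $\mathcal D(s)$ to $\sigma\ge\frac34$, with growth $O_{u,v}(e^{2|t|})$ for large $|t|$. Its only possible pole is at $s=1$. In view of Lemma \ref{lem:orth}(i), the residue there is $(4\pi)^k(f_u,f_v)/\Gamma(k)$ in both cases.

The substitution $z\mapsto qz$ conjugates $\Gamma_0(q)$ to a subgroup of $SL_2(\mathbb Z)$ of index at most $q^2$. Hence $\int_{\Gamma_0(q)\backslash\mathfrak h}Y^{3/4}\,d\mu\ll q^2$. Also $\Phi\ll\sqrt{uv}$ by \eqref{eq:sup}. It follows that
\[
\mathcal D(\tfrac34+it)\ll(uv)^5e^{2|t|}.
\]
By Mellin inversion, the sum in the lemma equals
\[
\frac1{2\pi i}\int_{2-i\infty}^{2+i\infty}\mathcal D(s)\sqrt\pi\,e^{s^2/4}x^s\,ds.
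\]
Moving the line of integration to $\sigma=\frac34$ completes the proof.
\end{proof}

The next lemma allows us to discard integers with a large square factor.

\begin{lemma}\label{lem:squares}
Let $f\in S_k^*(N,\chi)$ and $\delta>0$. There are integers $K>N$ and $J\ge1$ with the following property. Let $\mathcal B$ be the set of integers divisible by $p^2$ for some $p>K$ or by $p^{2J}$ for some $p\le K$. Then, for $T\ge3$,
\[
\sum_{\substack{n\le T\\n\in\mathcal B}}\frac{|a_f(n)|^2}{n}\le\delta\cL.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:RS}, the formula $\|g\|_*^2=\sup_{x\ge1}x^{-1}\sum_{n\le x}|a_g(n)|^2$ defines a norm on each space of cusp forms. By partial summation,
\begin{equation}\label{eq:multiples}
\sum_{\substack{n\le T\\u\mid n}}\frac{|a_f(n)|^2}{n}\ll\frac{\|f_u\|_*^2}{u}\,\cL.
\end{equation}
Expanding $f$ in a basis of Hecke eigenforms and using \eqref{eq:Hecke}, we see that $\|f_{p^2}\|_*\ll1$ uniformly for $p\nmid N$. The primes $p>K$ therefore contribute $O(\cL/K)$, which is at most $\frac12\delta\cL$ if $K$ is large.

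Now fix $p\le K$, and consider the operator $g\mapsto g_{p^2}$ on the finite-dimensional space $S_k(Np,\chi)$. An eigenfunction $g$ with eigenvalue $\beta$ satisfies $a_g(p^{2j}n)=\beta^ja_g(n)$. Since $a_g(n)=o(\sqrt n)$, this forces $|\beta|<p$. Consequently $p^{-J}\|f_{p^{2J}}\|_*\to0$ as $J\to\infty$. By \eqref{eq:multiples}, the primes $p\le K$ contribute at most $\frac12\delta\cL$ once $J$ is large.
\end{proof}

For fixed $K$ and fixed $0<\eta\le10^{-3}$, put
\begin{equation}\label{eq:param}
y=T^{\eta^3},\qquad M=T^{\eta^2}.
\end{equation}
Let $\mathcal M$ be the set of squarefree $m\le M$ whose prime factors all lie in $(K,y]$. Call an integer \emph{rough} if all its prime factors exceed $y$. The following estimate is the main step toward Proposition \ref{prop:UI}. Cancellation in bilinear forms with the kernel $a_g(mr)$ was found by Duke and Iwaniec \cite{DI}. We need only a very short variable $m$, but we cannot afford to lose any unbounded factor.

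\begin{lemma}\label{lem:sieve}
Let $g\in S_k(N',\chi')$, where no prime factor of $N'$ exceeds $K$. Let $X(m)$ be complex numbers with $|X(m)|\le1$. If $T$ is large and $x\ge T^\eta$, then
\[
\sum_{\substack{x<r\le ex\\r\ \mathrm{rough}}}\bigg|\sum_{m\in\mathcal M}\frac{a_g(mr)X(m)}{\sqrt m}\bigg|^2\ll_{g,K}x.
\]
\end{lemma}

\begin{proof}
We use Selberg's sieve weights for the primes in $(K,y]$; see \cite[Chapter 6]{IK}. These are real numbers $\lambda_d$, supported on squarefree $d\le y$ composed of such primes, with $\lambda_1=1$, $|\lambda_d|\le1$, and
\[
\sum_{d_1,d_2}\frac{\lambda_{d_1}\lambda_{d_2}}{[d_1,d_2]}\ll_K\frac1{\log y}.
\]
Put $\nu(r)=(\sum_{d\mid r}\lambda_d)^2$. A rough integer $r$ has $\nu(r)=1$ and is coprime to every $m\in\mathcal M$. Since $W\ge1/e$ on $[1,e]$, the sum in the lemma is at most
\begin{equation}\label{eq:expand}
e\sum_{r=1}^\infty\nu(r)W\Big(\frac rx\Big)\bigg|\sum_{\substack{m\in\mathcal M\\(m,r)=1}}\frac{a_g(mr)X(m)}{\sqrt m}\bigg|^2\le e\sum_{m,m'\in\mathcal M}\frac{|C(m,m')|}{\sqrt{mm'}},
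\end{equation}
where
\[
C(m,m')=\sum_{(r,mm')=1}\nu(r)\,a_g(mr)\overline{a_g(m'r)}\,W\Big(\frac rx\Big).
\]

Suppose first that $m\ne m'$. Expand $\nu(r)$, and detect the coprimality condition with the M\"obius function. This writes $C(m,m')$ as a combination, with coefficients of modulus at most $1$, of at most $M^2y^2\le M^4$ sums
\[
\sum_{n=1}^\infty a_g(mDn)\overline{a_g(m'Dn)}\,W\Big(\frac{Dn}x\Big),\qquad D\le M^2y^2\le M^4 .
\]
As $m$ and $m'$ are distinct and squarefree, $mm'D^2$ is not a square. By Lemmas \ref{lem:orth}(i) and \ref{lem:RS}, each of these sums is $O(M^{50}x^{3/4})$. Hence $C(m,m')\ll M^{54}x^{3/4}$.

For the diagonal terms, put
\[
\nu_m(r)=\bigg(\sum_{\substack{d\mid r\\(d,m)=1}}\lambda_d\bigg)^2,\qquad G_m=\sum_{(d_1d_2,m)=1}\frac{\lambda_{d_1}\lambda_{d_2}}{[d_1,d_2]}.
\]
The function $\nu_m$ is non-negative and agrees with $\nu$ on the integers coprime to $m$. If $(d_1d_2,m)=1$ and $\lambda_{d_1}\lambda_{d_2}\ne0$, then $m[d_1,d_2]$ is squarefree and coprime to $N'$. Lemmas \ref{lem:orth}(ii) and \ref{lem:RS} therefore give
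\[
C(m,m)\le\sum_{r=1}^\infty\nu_m(r)|a_g(mr)|^2\,W\Big(\frac rx\Big)=C_k\,(g,g)\,G_m\,x+O\big(M^{54}x^{3/4}\big).
\]
Now $\nu_m$ has mean value $G_m$ and a period coprime to $m$. So $G_m\varphi(m)/m$ is the mean value of $\nu(r)\mathbf 1_{(r,m)=1}$, which is at most the mean value $G_1$ of $\nu$. By Mertens' theorem,
\[
\sum_{m\in\mathcal M}\frac{G_m}m\le G_1\sum_{m\in\mathcal M}\frac1{\varphi(m)}\le G_1\prod_{p\le y}\Big(1+\frac1{p-1}\Big)\ll_K1 .
\]
The right-hand side of \eqref{eq:expand} is thus $O(x+M^{56}x^{3/4})$. This is $O(x)$, since $56\eta^2<\eta/4$.
\end{proof}

\section{Proof of Proposition \ref{prop:mass}}

Let
\[
\psi(t)=\min\Big(1,\ \frac{\cL}{100}\operatorname{dist}(t,\mathcal Z)\Big).
\]
This function vanishes at $T$, at $2T$, and at every simple zero of $Z$ between them. It equals $1$ on $[T,2T]\setminus\cE$. We apply Lemma \ref{lem:ineq} to $Z$ and $\psi$ with $\kappa=\frac12$, working in the variable $x=\cL t$. In this variable the derivatives of $Z$ are the functions $Z_j$, and $|d\psi/dx|\le\frac1{100}$. Hence
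\[
\sqrt{\frac23}\,\|\psi Z_1\|_2\le\big\|Z_2+\tfrac12Z_0\big\|_2+\frac1{150}\|Z_1\|_2 .
\]
By Lemma \ref{lem:moments}, it follows that
\begin{equation}\label{eq:away}
\|\psi Z_1\|_2\le\bigg(\sqrt{\frac7{40}}+\frac{\sqrt2}{300}+o(1)\bigg)\sqrt V\le0.424\sqrt V
\end{equation}
for large $T$. Since $0\le1-\psi\le\mathbf 1_{\cE}$, we also have
\[
\langle Z_1,P\rangle=\langle\psi Z_1,P\rangle+\langle Z_1,(1-\psi)P\rangle\le\|\psi Z_1\|_2\|P\|_2+\|Z_1\|_2\|\mathbf 1_{\cE}P\|_2 .
\]
For large $T$, Lemma \ref{lem:moments} gives
\[
\langle Z_1,P\rangle\ge0.29\,V,\qquad\|P\|_2\le0.541\sqrt V,\qquad\|Z_1\|_2\le0.6\sqrt V .
\]
Since $0.424\times0.541<0.23$, these bounds and \eqref{eq:away} imply that $\|\mathbf 1_{\cE}P\|_2\ge\frac1{10}\sqrt V$. Finally $|P|\le2|A|$, so
\[
\frac1T\int_{\cE}|A(t)|^2\,dt\ge\frac V{400}=\frac{c_F\cL}{200}.
\]
This proves the proposition. \qed

\section{Proof of Proposition \ref{prop:UI}}

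The polynomial $A$ depends linearly on $f$, so by the triangle inequality we may assume that $f\in S_k^*(N,\chi)$. Take $K$, $J$ and $\mathcal B$ from Lemma \ref{lem:squares} with $\delta=\varepsilon^2/4$, and let $\mathcal H$ be the set of divisors of $\prod_{p\le K}p^{2J}$. Let $0<\eta\le10^{-3}$ be a constant to be chosen below, and let $T$ be large in terms of $K$, $J$ and $\eta$. We use the notation introduced in and after \eqref{eq:param}, and we write $\mathcal R$ for the set of rough integers in $(T^\eta,T^{1/2-\eta}]$. Define
\[
A_1(t)=\sum_{h\in\mathcal H}\frac{S_h(t)}{h^{1/2+it}},\qquad S_h(t)=\sum_{m\in\mathcal M}\sum_{r\in\mathcal R}\frac{a_f(hmr)\,\ell(r)}{(mr)^{1/2+it}},
\]
and put $A_2=A-A_1$. The integers $hmr$ occurring here are distinct. They do not exceed $\sqrt T$, because $hm\le T^\eta$.

\smallskip

We first bound $A_2$. By Lemma \ref{lem:MV}, $\|A_2\|_2^2$ is at most twice the sum of the squared moduli of the coefficients of $A_2$. If $n=hmr$ occurs in $A_1$, then $|\ell(n)-\ell(r)|\le\eta$, so these integers contribute $O(\eta^2\cL)$ to that sum. Every other $n\le\sqrt T$ contributes at most $|a_f(n)|^2/n$. The integers in $\mathcal B$ contribute at most $\varepsilon^2\cL/4$. By \eqref{eq:RS}, the integers with $n\le T^{2\eta}$ or $n>T^{1/2-\eta}$ contribute $O(\eta\cL)$.

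Each remaining $n$ factors as $hmr$, where $h\in\mathcal H$, the integer $m$ is a product of distinct primes in $(K,y]$, and $r$ is rough. If $m\le M$, then $r\in\mathcal R$ and $n$ occurs in $A_1$. So $m>M$, and these integers contribute at most
\[
\frac1{\log M}\sum_{K<p\le y}\frac{\log p}{p}\sum_{T^\eta<n\le T}\frac{|a_f(pn)|^2}{n}.
\]
For $K<p\le y$ and $x\ge T^\eta$, Lemmas \ref{lem:orth}(ii) and \ref{lem:RS} give
\[
\sum_{x<n\le ex}|a_f(pn)|^2\ll x+y^{10}x^{3/4}\ll x.
\]
The contribution is therefore $\ll\cL\log y/\log M=\eta\cL$. Altogether,
\[
\|A_2\|_2^2\le\big(\tfrac12\varepsilon^2+O(\eta)\big)\cL,
\]
with an implied constant that depends only on $f$. We now fix $\eta$ so small that $\|A_2\|_2\le\varepsilon\sqrt{\cL}$.

\smallskip

It remains to show that $\|S_h\|_4\ll\sqrt{\cL}$ for each of the finitely many $h\in\mathcal H$. From here on, implied constants may depend on $\varepsilon$. We pass to a random model and condition on the small primes, a device used by Harper \cite{Har} for random multiplicative functions. Let $X$ be the completely multiplicative function whose values $X(p)$ are independent and uniformly distributed on the unit circle. The Dirichlet polynomial $S_h^2$ has length at most $T$. By Lemma \ref{lem:MV} and the orthonormality of the variables $X(n)$,
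\[
\|S_h\|_4^4\ll\mathbb E\,\bigg|\sum_{r\in\mathcal R}B_rX(r)\bigg|^4,\qquad\text{where}\quad B_r=\frac{\ell(r)}{\sqrt r}\sum_{m\in\mathcal M}\frac{a_f(hmr)X(m)}{\sqrt m}.
\]
The numbers $B_r$ depend only on the $X(p)$ with $p\le y$, and the $X(r)$ depend only on the $X(p)$ with $p>y$. A rough integer $n\le T$ has at most $\eta^{-3}$ prime factors, and hence at most $2^{\eta^{-3}}$ divisors. Conditionally on the $X(p)$ with $p\le y$, the expectation above is therefore
\[
\sum_{n}\bigg|\sum_{\substack{r_1,r_2\in\mathcal R\\r_1r_2=n}}B_{r_1}B_{r_2}\bigg|^2\le2^{\eta^{-3}}\bigg(\sum_{r\in\mathcal R}|B_r|^2\bigg)^2 .
\]
Cover $\mathcal R$ by $O(\cL)$ intervals $(x,ex]$ with $x\ge T^\eta$, and apply Lemma \ref{lem:sieve} to $g=f_h$ on each of them. This is permitted because the level $Nh$ has no prime factor greater than $K$. We obtain
\[
\sum_{r\in\mathcal R}|B_r|^2\ll\cL,
\]
uniformly in the values $X(p)$. Hence $\|S_h\|_4^4\ll\cL^2$, and summing over $h$ gives $\|A_1\|_4\ll\sqrt{\cL}$. This completes the proof of Proposition \ref{prop:UI}, and with it the proof of Theorem \ref{thm:main}. \qed

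\end{document}
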